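\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\ch}{ch}
\newcommand{\m}{\mathfrak m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
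\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}

\begin{document}

\title[Wahl's asymptotic Riemann--Roch conjecture]
{Wahl's asymptotic Riemann--Roch conjecture for two-dimensional normal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Local Chern class, Riemann--Roch formula, reflexive module,
numerically flat bundle, normal surface singularity}
\subjclass[2020]{Primary: 14J17; Secondary: 14C17, 14C40, 14J60, 13C14}

\begin{abstract}
Let $\cF$ be a vector bundle on a resolution of a two-dimensional normal
singularity of characteristic zero. For rank two, Wahl defined a real number
$c_2(\cF)$ and conjectured that it governs the growth of the local Euler
characteristics of the symmetric powers of $\cF$.

We prove this conjecture for all singularities and in every rank, with an
error term of optimal order. We also prove that $c_2(\cF)$ is rational, with
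a denominator depending only on the rank and the resolution graph. Both results
come from a structure theorem: after a finite extension of the ring, every
reflexive module extends to a numerically flat bundle on a resolution.
\end{abstract}

\maketitle

\section{Introduction}

In 1993 Wahl \cite{Wa} attached local Chern classes to a rank two vector bundle
on a resolution of a surface singularity, and Langer \cite{L1} later extended
the construction to all ranks. Let $X\to\Spec A$ be a resolution of a
two-dimensional normal singularity of characteristic zero, with exceptional
set $E$, and let $\cF$ be a vector bundle of rank $r$ on $X$. Its
{\bf local Euler characteristic} is
\[
\chi(\cF)=\ell_A\bigl(H^0(X\setminus E,\cF)/H^0(X,\cF)\bigr)+h^1(\cF).
\]
The class $c_1(\cF)$ is the $\Q$-cycle on $E$ numerically equivalent to
$\det\cF$, and the {\bf local second Chern class} is the real number
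\begin{equation}\label{eq:c2}
c_2(\cF)=\inf\ \frac{1}{\deg f}\sum_{a<b}c_1(\cL_a)c_1(\cL_b).
\end{equation}
Here $f\colon Y\to X$ runs over the generically finite covers, and
$\cL_1,\dots,\cL_r$ over the quotients of the complete flags of subbundles of
$f^*\cF$. Wahl's Main Conjecture \cite[3.3]{Wa} predicts that, for $r=2$,
\[
\lim_{m\to\infty}\frac{\chi(S^m\cF)}{m^3}=\frac{c_2(\cF)-c_1(\cF)^2}{6}.
\]

Our purpose is to prove this conjecture and to show that the infimum
\eqref{eq:c2} is a rational number.

Wahl treated the bundles on a cone that are pulled back from the base curve.
Langer \cite{L1} proved one of the two inequalities in rank two, and proved the
conjecture for quotient singularities and for quotients of cones over elliptic
curves. In positive characteristic he characterized $c_2$ by Frobenius
pull-backs \cite[Theorem 3.15]{L2}; this study is continued in \cite{L3}.
Du \cite{Du} recently disproved a different conjecture from \cite{Wa}, the
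vanishing of $c_2$ for logarithmic cotangent bundles. As far as we know, the
Main Conjecture and the rationality of $c_2$ have remained open in
characteristic zero.

We show that, {\bf for every singularity and every rank, $c_2(\cF)$ is
rational} (Theorem \ref{t:rat}) {\bf and}
\[
\chi(S^m\cF)=\frac{c_2(\cF)-c_1(\cF)^2}{(r+1)!}\,m^{r+1}+O(m^r).
\]
In fact Theorem \ref{t:wahl} determines the coefficient of $m^r$ as well.

One step of the proof uses an argument from the work of Okuma, Watanabe and Yoshida
\cite{OWY} on almost Gorenstein rings. They represent the canonical module by
an extremal sheaf on $X$ and write a length as an intersection number plus a
defect. The cokernel of a general section lives on an affine curve, and this
bounds the defect by the geometric genus, so that it disappears in the limit
\cite[Lemma 2.2, Theorem 4.3]{OWY}. We use a similar decomposition for all reflexive
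modules at once, and so we need to bound the defect by a constant times the rank.
The general section argument gives the upper bound, which is the side already
accessible in \cite{L1}. For the lower bound we construct a second extremal
sheaf, by minimizing $c_2-c_1^2/2$ among extensions with fractional poles along
$E$. The new point is that this minimum is attained and is equal to zero.

The construction uses Kawamata's coverings \cite{KMM}, the dictionary between
equivariant and parabolic bundles \cite{Bi}, and the parabolic Chern character
\cite{Mo,IS}; we prove the local statements that we need. Improving an extension
by elementary modifications is Langton's method \cite{Lt}. Chen and Sun \cite{CS}
applied it to the blowing up of a smooth point.

Section \ref{s:pre} introduces the defect and bounds it from above.
In Section \ref{s:flat}, we show that $c_2$ vanishes for numerically flat bundles.
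In Section \ref{s:model}, we prove that every bundle has a numerically flat
model on a finite cover, and deduce rationality.
In Section \ref{s:RR}, we bound the defect from below and prove the conjecture.
Section \ref{s:proj} gives applications to normal projective surfaces, and
Section \ref{s:ex} uses cone singularities to test the sharpness of the results.

\section{Preliminaries}\label{s:pre}

We fix an algebraically closed field $k$ of characteristic zero. Except in
Section \ref{s:proj}, $(A,\m)$ is an excellent henselian normal local domain of
dimension two with coefficient field $k$. This includes the local rings of
complex analytic germs, which are the setting of \cite{Wa}; bundles near the
exceptional set are then algebraic by relative GAGA.

Let $\pi\colon X\to\Spec A$ be a resolution whose closed fibre is a curve
$E=\bigcup_{i=1}^nE_i$. It is {\em good} if $E$ has simple normal crossings.
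A {\em cycle} is a divisor supported on $E$. The intersection form on cycles is
negative definite. We write $K_X$ for the $\Q$-cycle with
$K_XE_i=2p_a(E_i)-2-E_i^2$, and $p_g(A)=h^1(\cO_X)$. A {\em bundle} is a locally
free sheaf of finite rank, and a {\em flag} is a filtration by subbundles whose
successive quotients are line bundles.

\subsection{Covers and local Chern classes}

A {\em cover} is an $A$-morphism $f\colon Y\to X$, where $Y$ is a resolution of
the normalization $B$ of $A$ in a finite extension of its fraction field.
The ring $B$ satisfies the same assumptions as $A$. We have
$c_1(f^*\cF)=f^*c_1(\cF)$ and $(f^*D)^2=(\deg f)D^2$ for a $\Q$-cycle $D$.
Any two covers are dominated by a third. A flag in the generic fibre of $\cF$ is
a rational section of the flag bundle, so it extends to a flag on some birational
cover. This explains \eqref{eq:c2}.

It is more convenient to work with
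\begin{equation}\label{eq:eps}
\ve(\cF):=c_2(\cF)-\frac12c_1(\cF)^2
=\inf\ \frac{-1}{2\deg f}\sum_{a=1}^rc_1(\cL_a)^2 .
\end{equation}
The quantity under the infimum does not change when a flag is pulled back to a
further cover. From this and the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:basic}
\ve(f^*\cF)=(\deg f)\,\ve(\cF),\qquad
\ve(\cF)\ge-\frac{c_1(\cF)^2}{2r}\ge0 .
\end{equation}

\begin{defn}
The {\em defect} of $\cF$ is
\[
\eta(\cF)=\chi(\cF)-\ve(\cF)-\tfrac12K_Xc_1(\cF).
\]
\end{defn}

Each of the three terms is unchanged by pull-back to a birational cover.
For $\chi$, this is because $Rf_*\cO_Y=\cO_X$ for such a cover.

\subsection{Modifications}

A {\em modification} of $\cF$ is a bundle $\cG$ on $X$ together with an
identification of $\cG$ and $\cF$ on $X\setminus E$. The next lemma shows that
the defect depends only on the reflexive module $H^0(X\setminus E,\cF)$.

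\begin{lem}[cf. \cite{Wa,L1}]\label{l:mod}
Let $\cG$ be a modification of $\cF$.
\begin{enumerate}
\item Let $f$ be a cover, and suppose that $f^*\cF$ and $f^*\cG$ have flags
that agree generically, with quotients $\cL_a$ and $\cM_a$. Then
\[
\ve(\cF)-\ve(\cG)=\frac1{2\deg f}\sum_a\bigl(c_1(\cM_a)^2-c_1(\cL_a)^2\bigr).
\]
\item We have $\eta(\cF)=\eta(\cG)$ and $\ve(\cF)-\ve(\cG)\in\frac12\Z$.
\item If $\cF\subset\cG$ and $\cG/\cF$ is a bundle of rank $s$ on a reduced
cycle $D$, then $\ve(\cF)-\ve(\cG)=\deg(\cG/\cF)-\frac s2D^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Put
\[
\delta(\cF,\cG)=\chi(\cF)-\chi(\cG)+\tfrac12K_X\bigl(c_1(\cG)-c_1(\cF)\bigr).
\]
This lies in $\frac12\Z$, because $c_1(\cG)-c_1(\cF)$ is an integral cycle.
If $\cF\subset\cG$, the long exact cohomology sequence gives
\begin{equation}\label{eq:index}
\chi(\cF)-\chi(\cG)=h^0(\cG/\cF)-h^1(\cG/\cF).
\end{equation}

We claim that the right side in (1) equals $\delta(\cF,\cG)$.
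First let $f$ be the identity. Comparing both bundles with $\cF(-jE)$ for
large $j$, we may assume that $\cF\subset\cG$. Then $\cM_a=\cL_a(D_a)$ with
cycles $D_a\ge0$, and $\cG/\cF$ is filtered by the sheaves $\cM_a|_{D_a}$.
By \eqref{eq:index} and the Riemann--Roch theorem on $D_a$,
\[
\delta(\cF,\cG)=\sum_a\bigl(c_1(\cM_a)D_a-\tfrac12D_a^2\bigr)
=\tfrac12\sum_a\bigl(c_1(\cM_a)^2-c_1(\cL_a)^2\bigr).
\]
The claim follows for birational $f$, since $\delta$ is invariant under
birational pull-back. For arbitrary $f$, compute both $\delta(\cF,\cG)$ and
$\delta(f^*\cF,f^*\cG)$ in this way from one generic flag defined on $X$.
We find $\delta(f^*\cF,f^*\cG)=(\deg f)\delta(\cF,\cG)$. The case of the
identity, applied on $Y$ to the given flags, now proves the claim.

A flag of $f^*\cF$ induces one of $f^*\cG$ after a further birational cover,
and conversely. Taking infima in the claim therefore gives
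$\ve(\cF)-\ve(\cG)=\delta(\cF,\cG)$. This proves (1) and (2).
Statement (3) follows from \eqref{eq:index} and the Riemann--Roch theorem on $D$.
\end{proof}

\subsection{The exact sequence given by general sections}

The following is the higher rank form of \cite[Lemma 2.2]{OWY}. For reflexive
modules on rational singularities, the sequence in its proof goes back to
Artin--Verdier \cite{AV} and Esnault \cite{Es}.

\begin{lem}\label{l:affine}
Let $\cM$ be a bundle of rank $r$ that is generated by global sections at the
generic point of each $E_i$. Then $h^1(\cM)\le r\,p_g(A)$.
\end{lem}

\begin{proof}
Since $k$ is infinite, $r$ general sections form a basis of $\cM$ at these
generic points. They give an exact sequence
\[
0\to\cO_X^{\oplus r}\to\cM\to\cU\to0
\]
in which the support of $\cU$ meets $E$ in a finite set. This support is finite
over $\Spec A$, hence affine. So $H^1(\cU)=0$, and $H^1(\cO_X)^{\oplus r}$ maps
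onto $H^1(\cM)$.
\end{proof}

\begin{prop}[cf. \cite{L1}]\label{p:upper}
Every bundle $\cF$ of rank $r$ satisfies
$\eta(\cF)\le r\bigl(p_g(A)-K_X^2/8\bigr)$.
\end{prop}

\begin{proof}
Let $M=H^0(X\setminus E,\cF)$ and $\cM=(\pi^*M)^{**}$. Then $\cM$ is a
modification of $\cF$ with $H^0(\cM)=M$, and Lemma \ref{l:affine} applies to it.
Hence $\chi(\cM)\le r\,p_g(A)$. Put $c=c_1(\cM)$. By Lemma \ref{l:mod} and
\eqref{eq:basic},
\[
\eta(\cF)=\eta(\cM)\le r\,p_g(A)+\frac{c^2}{2r}-\frac{K_Xc}{2}
=r\,p_g(A)+\frac{(c-\frac r2K_X)^2}{2r}-\frac{rK_X^2}{8}.
\]
The middle term on the right is not positive.
\end{proof}

\section{The case when $\cF$ is numerically flat}\label{s:flat}

We call a bundle on $X$ {\em numerically flat} if its pull-back to the
normalization of each $E_i$ is semistable of degree zero. On a smooth projective
curve in characteristic zero, a bundle of degree zero is semistable if and only
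if it is nef, and tensor products of nef bundles are nef
\cite[\S\S 6.2, 6.4]{Laz}. Hence numerical flatness is preserved by duals,
tensor products, extensions, direct summands and pull-back to covers.

\begin{thm}\label{t:flat}
If $\cF$ is numerically flat, then $\ve(\cF)=0$.
\end{thm}

\begin{proof}
We have $c_1(\cF)=0$, and we may assume that $r\ge2$ and that $X$ is good.
Let $p\colon\bF\to X$ be the flag bundle of $\cF$, of relative dimension $s$,
with tautological line bundles $\cL_1,\dots,\cL_r$. Put $\bF_i=p^{-1}(E_i)$.
Let $\Lambda$ be the sum of the determinants of the tautological quotient
bundles. It is $p$-ample. It is nef on each $\bF_i$, because these determinants
are quotients of the bundles $p^*\bigwedge^j\cF$. Choose a divisor $H$ on $X$
such that $\Lambda+p^*H$ is ample. Then, for every $m\ge1$, the divisor
$m\Lambda+p^*H$ is ample on the closed fibre, and so it is ample on $\bF$.

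Let $Y\subset\bF$ be cut out by $s$ general sections of a very ample multiple
$l(m\Lambda+p^*H)$. By Bertini's theorem, each $C_i=Y\cap\bF_i$ is a smooth
irreducible curve. Its degree over $E_i$ is $e=(lm)^se_0$, where $e_0>0$ is the
degree of $\Lambda$ on a fibre of $p$. In particular, $f=p|_Y$ has finite fibres
over the closed points of $X$, and so it is finite.

At a closed point of $C_i$, the $s$ equations of $Y$ and the equation of $E_i$
are part of a regular system of parameters of $\bF$. Hence $Y$ is regular of
dimension two, and $f$ is flat of degree $e$. The curve $\bigcup C_i$ is
connected and contains every closed point of $Y$, so $Y$ is connected. Thus $f$
is a cover, and its exceptional curves are exactly the curves $C_i=f^*E_i$.

Computing on $\bF_i$, we have
\[
\deg\cL_a|_{C_i}
=l^s\bigl(m^s\,\cL_a\cdot\Lambda^s
+s\,m^{s-1}\,\cL_a\cdot\Lambda^{s-1}\cdot p^*H\bigr).
\]
The number $\cL_a\cdot\Lambda^s$ is the push-forward of a polynomial of degree
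$s+1$ in the Chern roots of $\cF|_{E_i}$. It is therefore a multiple of
$\deg\cF|_{E_i}=0$. So $\deg\cL_a|_{C_i}=e\,b_{a,i}/m$, with $b_{a,i}\in\Q$
independent of $l$ and $m$. Let $D_a$ be the $\Q$-cycle on $X$ with
$D_aE_i=b_{a,i}$. Then $c_1(\cL_a|_Y)=f^*D_a/m$, and \eqref{eq:eps} gives
\[
0\le\ve(\cF)\le-\frac1{2m^2}\sum_aD_a^2 .
\]
Now let $m\to\infty$.
\end{proof}

\section{Numerically flat models}\label{s:model}

In this section $X$ is a good resolution. We reduce an arbitrary bundle to the
case of Section \ref{s:flat}, using the following covers
(cf. \cite[Theorem 1-1-1]{KMM}).

Let $N\ge1$. Choose a cycle $Z$ such that every $\cO_X(-E_i-NZ)$ is very ample,
and take two general sections $g_i,g_i'$ of each of these sheaves. Then
\[
\di(g_i)=E_i+NZ+\Gamma_i,\qquad \di(g_i')=E_i+NZ+\Gamma_i',
\]
where the $2n$ affine curves $\Gamma_i,\Gamma_i'$ are disjoint and meet $E$
transversally at smooth points. Let $f\colon Y\to X$ be the normalization in the
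field generated by the $N$-th roots of all $g_i$ and $g_i'$.

At a closed point of $X$ there are regular parameters $x,y$ such that, modulo
units and $N$-th powers, these functions generate the same group as $x$, or as
$x$ and $y$. So the complete local rings of $Y$ have the form $k[[x^{1/N},y]]$
or $k[[x^{1/N},y^{1/N}]]$. It follows that $Y$ is a good resolution and that
\[
f^*E_i=NC_i
\]
with $C_i$ smooth, possibly disconnected. The Galois group $G$ is abelian of
order at most $N^{2n}$. We call $f$ a {\em Kawamata cover of level $N$}.
A Kawamata cover of level $lN$ factors through one of level $N$, defined by
the same functions.

\begin{thm}\label{t:model}
There is an integer $N$, depending only on $r$ and the matrix $(E_iE_j)$, with
the following property. For every bundle $\cF$ of rank $r$ on $X$, there are a
Kawamata cover $f\colon Y\to X$ of level $N$ and a $G$-invariant modification
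$\cH$ of $f^*\cF$ that is numerically flat.
\end{thm}

We call such an $\cH$ a {\em numerically flat model} of $\cF$. The proof needs
three lemmas, which describe the invariant modifications and their values
of $\ve$.

\subsection{Weighted bundles}

A {\em flagged bundle} is a bundle $\cG$ of rank $r$ on $X$ with a flag
\[
0=V_{i,0}\subset V_{i,1}\subset\dots\subset V_{i,r}=\cG|_{E_i}
\]
for each $i$. We put $d_{i,a}=\deg(V_{i,a}/V_{i,a-1})$.

A local frame of $\cG$ is {\em adapted} if each $V_{i,a}$ is spanned by some of
its members. A member has {\em index $a$ along $E_i$} if it generates
$V_{i,a}/V_{i,a-1}$. Adapted frames also exist at a node $P\in E_i\cap E_j$.
Indeed, the two flags in the fibre at $P$ have a common adapted basis. Extend
each basis vector along $E_i$ and along $E_j$ inside the appropriate subbundles,
and lift the resulting section from $E_i\cup E_j$ to $X$. The member of index $a$
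along $E_i$ then has index $\sigma_{P,i}(a)$ along $E_j$, where the permutation
$\sigma_{P,i}$ is the relative position of the two flags at $P$.

Let $\Sigma\subset\R^{nr}$ be the polytope of all $\al=(\al_{i,a})$ with
\[
1\ge\al_{i,1}\ge\dots\ge\al_{i,r}\ge0\qquad(1\le i\le n).
\]
Let $\al\in\Sigma$ be rational, and let $f\colon Y\to X$ be a cover on which all
divisors $\al_{i,a}f^*E_i$ are integral. For a member $e$ of an adapted frame,
write $\al_i(e)=\al_{i,a}$ if $e$ has index $a$ along $E_i$. We define a
modification of $f^*\cG$ locally by
\[
\cG_\al=\bigoplus_{b=1}^r\cO_Y\Bigl(\sum_i\al_i(e_b)f^*E_i\Bigr)e_b .
\]
This does not depend on the adapted frame. For if $e'=\sum h_be_b$ is a member of
another one and $\al_i(e')>\al_i(e_b)$, then $h_b$ vanishes on $E_i$, while
$\al_i(e')-\al_i(e_b)\le1$.

The construction commutes with pull-back to further covers. So the number
\[
\ve(\cG,\al):=\ve(\cG_\al)/\deg f\ \ge0
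\]
is independent of $f$.

\begin{lem}[cf. \cite{Bi}]\label{l:desc}
Let $f$ be a Kawamata cover of level $N$. Every $G$-invariant modification $\cH$
of $f^*\cF$ equals $\cG_\al$ for some flagged modification $\cG$ of $\cF$ and
some $\al\in\Sigma\cap\frac1N\Z^{nr}$ with all $\al_{i,a}<1$.
\end{lem}

\begin{proof}
The sheaf $\cG=(f_*\cH)^G$ is reflexive, hence locally free, and it is a
modification of $\cF$. Two modifications on $Y$ coincide if they coincide in
codimension one. So we may work over the local ring $O$ of $X$ at the generic
point of $E_i$.

Let $O'$ be the semilocal ring of $Y$ over $O$, and let $T$ be the $O'$-lattice
given by $\cH$. The radical of $O'$ has a generator $u$ such that $x=u^N$ is a
uniformizer of $O$. The inertia group $I$ is cyclic of order $N$ and acts
faithfully on $ku$, and $O''=(O')^I$ is \'etale and Galois over $O$. Put
$T_j=(u^jT)^G$. Decomposing $T$ into eigenspaces of $I$ and using Galois descent,
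we obtain
\[
T=\bigoplus_{j=0}^{N-1}u^{-j}(u^jT)^I=\bigoplus_{j=0}^{N-1}u^{-j}O''T_j .
\]
The chain $T_0\supset T_1\supset\dots\supset T_N=xT_0$ filters the generic fibre
of $\cG|_{E_i}$. Refine it to a flag, which extends over the smooth curve $E_i$,
and give the weight $j/N$ to the quotients occurring in $T_j/T_{j+1}$.
In an adapted basis, the displayed formula reads
$T=\bigoplus_bu^{-N\al_i(e_b)}O'e_b$.
\end{proof}

\begin{lem}[cf. \cite{Mo,IS}]\label{l:quad}
For rational $\al\in\Sigma$, we have
\begin{equation}\label{eq:quad}
\ve(\cG,\al)=\ve(\cG)-\sum_{i,a}d_{i,a}\al_{i,a}-\frac12Q(\al),
\end{equation}
where
\[
Q(\al)=\sum_{i,a}E_i^2\,\al_{i,a}^2
+2\sum_{i<j}\ \sum_{P\in E_i\cap E_j}\ \sum_a\al_{i,a}\,\al_{j,\sigma_{P,i}(a)} .
\]
The quadratic form $Q$ is negative definite on $\R^{nr}$.
\end{lem}

\begin{proof}
Take a Kawamata cover of a level $N$ with $N\al$ integral. We can go from $0$ to
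$\al$ inside $\Sigma$ by raising one coordinate at a time by $1/N$. Since
\eqref{eq:quad} holds at $0$, it suffices to compare the two sides along one such
step $\beta\mapsto\beta'$, in the coordinate $(i,a)$.

The quotient $\cG_{\beta'}/\cG_\beta$ is a line bundle on $C_i$, generated by a
multiple of the frame member of index $a$. Away from the nodes it is canonically
the restriction to $C_i$ of
$f^*(V_{i,a}/V_{i,a-1})\otimes\cO_Y(\beta'_{i,a}f^*E_i)$. Over a node
$P\in E_i\cap E_j$ it is twisted further by $\beta_{j,\sigma_{P,i}(a)}f^*E_j$.
Let $w$ be the sum of the numbers $\beta_{j,\sigma_{P,i}(a)}$ over all nodes on
$E_i$. As $C_i\to E_i$ has degree $(\deg f)/N$,
\[
\deg(\cG_{\beta'}/\cG_\beta)
=\frac{\deg f}{N}\bigl(d_{i,a}+\beta'_{i,a}E_i^2+w\bigr).
\]
Since $C_i^2=(\deg f)E_i^2/N^2$, Lemma \ref{l:mod} (3) gives
\[
\ve(\cG,\beta)-\ve(\cG,\beta')
=\frac{d_{i,a}+\beta_{i,a}E_i^2+w}{N}+\frac{E_i^2}{2N^2}
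=\frac{d_{i,a}}N+\frac{Q(\beta')-Q(\beta)}2 .
\]
This proves \eqref{eq:quad}.

For $\al\in\R^{nr}$, let $t_i=(\sum_a\al_{i,a}^2)^{1/2}$. The Cauchy--Schwarz
inequality gives $Q(\al)\le(\sum_it_iE_i)^2$, which is negative unless $\al=0$.
\end{proof}

We use \eqref{eq:quad} to define $\ve(\cG,\al)$ on all of $\Sigma$. By
continuity it is nonnegative there. The degrees $d_{i,a}$ are unbounded as $\cG$
varies, but they do not affect the denominator of the minimum point.

\begin{lem}\label{l:denom}
There is an integer $N$, depending only on $r$ and $(E_iE_j)$, such that for
every flagged bundle $\cG$ of rank $r$ the function $\ve(\cG,\cdot)$ attains its
minimum on $\Sigma$ at a point of $\frac1N\Z^{nr}$.
\end{lem}

\begin{proof}
Regard $Q$ as a symmetric integer matrix and $d=(d_{i,a})$ as an integer vector.
A minimum point lies in the relative interior of some face of $\Sigma$. The
vertices of $\Sigma$ are integral, so we may assume that the face has positive
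dimension. For each such face, fix a parametrization $z\mapsto v+Jz$ of its
affine span, with $v$ integral and $J$ an injective integer matrix. At the
minimum point,
\[
(J^{t}QJ)\,z=-J^{t}(d+Qv).
\]
The right side is integral, and $J^tQJ$ is negative definite. Hence
$\det(J^tQJ)\,z$ is integral. There are finitely many faces, and $Q$ is determined
by $(E_iE_j)$ and one permutation for each node. So only finitely many
determinants occur, and we take for $N$ a positive common multiple of them.
\end{proof}

\subsection{Existence of the model and rationality}

\begin{proof}[Proof of Theorem \ref{t:model}]
Take $N$ from Lemma \ref{l:denom}. By \eqref{eq:quad} and Lemma \ref{l:mod} (2),
every flagged modification $\cG$ of $\cF$ satisfies
\begin{equation}\label{eq:discrete}
\min_{\al\in\Sigma}\ve(\cG,\al)\in
\Bigl(\ve(\cF)+\frac1{2N^2}\Z\Bigr)\cap[0,\infty).
\end{equation}
This set is discrete and bounded below. Hence there is a pair $(\cG,\al)$, with
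$N\al$ integral, that minimizes $\ve(\cG,\al)$ among all flagged modifications of
$\cF$ and all points of $\Sigma$.

Fix an integer $l>rN^{2n}\max_i|E_i^2|$, and take
\[
Y'\xrightarrow{\ g\ }Y\xrightarrow{\ f\ }X,
\]
where $f$ and $fg$ are Kawamata covers of levels $N$ and $lN$. Write
$g^*C_i=lC_i'$, and note that $l>r|C_i^2|$. Let $\cH=\cG_\al$ on $Y$; it is
$G$-invariant. By Lemma \ref{l:desc} and the choice of $(\cG,\al)$, every
Galois invariant modification $\cH'$ of $g^*\cH$ satisfies
\begin{equation}\label{eq:min}
\ve(\cH')\ge\ve(g^*\cH).
\end{equation}

Suppose that $\cH|_{C_i}$ has a $G$-invariant subbundle $\cV$ of rank $s$ and
degree at least $1$. Let $\cH'\subset(g^*\cH)(C_i')$ be the inverse image of the
subbundle $g^*\cV\otimes\cO_{C_i'}(C_i')$ on $C_i'$. It is an invariant
modification containing $g^*\cH$, with this subbundle as quotient.
By Lemma \ref{l:mod} (3),
\[
\ve(g^*\cH)-\ve(\cH')=(\deg g)\Bigl(\frac{\deg\cV}{l}+\frac{sC_i^2}{2l^2}\Bigr)>0,
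\]
contrary to \eqref{eq:min}.

Next suppose that $\deg\cH|_{C_i}\le-1$. For $\cH'=(g^*\cH)(-C_i')$, the same
lemma gives
\[
\ve(\cH')-\ve(g^*\cH)
=(\deg g)\Bigl(\frac{\deg\cH|_{C_i}}{l}-\frac{rC_i^2}{2l^2}\Bigr)<0,
\]
again contrary to \eqref{eq:min}.

The group $G$ permutes the components of $C_i$ transitively, and the first steps
of the Harder--Narasimhan filtrations on these components form a $G$-invariant
subbundle. So on each component $\cH$ has nonnegative degree and has no
subbundle of positive degree. It is therefore semistable of degree zero.
\end{proof}

\begin{thm}\label{t:rat}
For every bundle $\cF$ of rank $r$ and $N$ as in Lemma \ref{l:denom}, we have
$2N^2\ve(\cF)\in\Z$. In particular, $c_2(\cF)$ is a rational number whose
denominator divides $2N^2\det(E_iE_j)$.
\end{thm}

\begin{proof}
By Theorem \ref{t:flat}, the minimum found in the preceding proof is zero.
Now use \eqref{eq:discrete} and the fact that $\det(E_iE_j)\,c_1(\cF)^2\in\Z$.
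\end{proof}

\begin{rem}
On a given good cover, the numerically flat model is unique. Let $\cH_1,\cH_2$
be two of them, and let $D\ge0$ be the cycle of poles of the identity, viewed as a
rational section of $\cH_1^*\otimes\cH_2$. If $D>0$, some component $C$ of $D$
has $DC<0$. We then get a nonzero section of $(\cH_1^*\otimes\cH_2)(D)|_C$,
which is semistable of negative degree. This is impossible, so
$\cH_1\subset\cH_2$, and equality follows by symmetry.
\end{rem}

\section{The Euler characteristic of symmetric powers}\label{s:RR}

We may replace $X$ by a good resolution without changing $\chi$, $\ve$ or $\eta$.
The numerically flat model first supplies the missing bound for the defect.

\begin{thm}\label{t:defect}
Let $X$ be good, with $n$ exceptional curves. Every bundle $\cF$ of rank $r$
satisfies
\[
-n\,r\ \le\ \eta(\cF)\ \le\ \bigl(p_g(A)-K_X^2/8\bigr)\,r .
\]
Moreover, $\eta$ takes only finitely many values on bundles of a given rank.
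\end{thm}

\begin{proof}
The upper bound is Proposition \ref{p:upper}. By Lemma \ref{l:desc}, a
numerically flat model of $\cF$ has the form $\cG_\al$ with all $\al_{i,a}<1$.
Then $t\al\in\Sigma$ for all $t$ in a neighbourhood of $1$. The function
$t\mapsto\ve(\cG,t\al)$ is nonnegative there, and it vanishes at $t=1$ by
Theorem \ref{t:flat}. By \eqref{eq:quad}, it must be the polynomial
$-\frac12Q(\al)(t-1)^2$. Setting $t=0$, and using $c_1(\cG_\al)=0$, we obtain
\[
\ve(\cG)=-\tfrac12Q(\al),\qquad c_1(\cG)=-\sum_{i,a}\al_{i,a}E_i .
\]
The mixed terms of $Q(\al)$ are nonnegative, and
$\al_{i,a}^2E_i^2\ge\al_{i,a}E_i^2$. Since $\chi(\cG)\ge0$,
\begin{align*}
\eta(\cF)=\eta(\cG)
&\ge\frac12Q(\al)+\frac12\sum_{i,a}\al_{i,a}K_XE_i\\
&\ge\frac12\sum_{i,a}\al_{i,a}(E_i^2+K_XE_i)\ \ge\ -nr .
\end{align*}
Finally, Theorem \ref{t:rat} shows that the values of $\eta$ in rank $r$ have a
common denominator.
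\end{proof}

The model also shows that local Chern classes obey the usual rules for tensor
operations. Let $W$ be a rational representation of $GL_r$, and let $W(\cF)$ be
the associated bundle. Choose $u_W,v_W\in\Q$ such that
\[
\sum_\mu\Bigl(\sum_a\mu_at_a\Bigr)^2=u_W\sum_at_a^2+v_W\Bigl(\sum_at_a\Bigr)^2,
\]
where $\mu$ runs over the weights of $W$, counted with multiplicity.

\begin{prop}\label{p:tensor}
For bundles $\cF$ and $\cF'$ of ranks $r$ and $r'$, we have
\begin{align*}
\ve(W(\cF))&=u_W\,\ve(\cF)-\tfrac12v_W\,c_1(\cF)^2,\\
\ve(\cF\otimes\cF')&=r'\ve(\cF)+r\,\ve(\cF')-c_1(\cF)c_1(\cF').
\end{align*}
\end{prop}

\begin{proof}
Passing to a cover multiplies both sides by its degree. So we may assume that
$\cF$ has a numerically flat modification $\cH$, and that $\cF$ and $\cH$ have
flags that agree generically. Let $L_a$ and $M_a$ be the first Chern classes of
their quotients. We have $\sum M_a=0$. By Theorem \ref{t:flat} and
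Lemma \ref{l:mod} (1), $2\ve(\cF)=\sum(M_a^2-L_a^2)$.

The bundle $W(\cH)$ is a modification of $W(\cF)$. It is numerically flat, being
a direct summand of a sum of tensor products of copies of $\cH$ and $\cH^*$.
A flag in $W$ stable under the Borel subgroup induces flags of $W(\cF)$ and
$W(\cH)$ that agree generically. The same two results now give
\begin{align*}
2\ve(W(\cF))
&=\sum_\mu\Bigl\{\Bigl(\sum_a\mu_aM_a\Bigr)^2-\Bigl(\sum_a\mu_aL_a\Bigr)^2\Bigr\}\\
&=u_W\sum_a(M_a^2-L_a^2)-v_W\,c_1(\cF)^2 .
\end{align*}
This is the first formula. For the second, make the same choices for $\cF'$ and
expand
$2\ve(\cF\otimes\cF')=\sum_{a,b}\{(M_a+M_b')^2-(L_a+L_b')^2\}$.
\end{proof}

\begin{thm}\label{t:wahl}
Let $\cF$ be a bundle of rank $r$ on any resolution $X$, and write
$c_j=c_j(\cF)$. Then
\begin{align*}
\chi(S^m\cF)={}&\binom{m+r}{r+1}\Bigl(c_2-\frac{c_1^2}2\Bigr)
-\binom{m+r-1}{r+1}\frac{c_1^2}2\\
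&+\binom{m+r-1}{r}\frac{K_Xc_1}2+\eta_m
\end{align*}
for all $m\ge1$, where $|\eta_m|\le C\binom{m+r-1}{r-1}$ and $C$ depends only on
$A$. In particular,
\[
\chi(S^m\cF)=\frac{c_2-c_1^2}{(r+1)!}\,m^{r+1}+O(m^r),
\]
and Wahl's Main Conjecture holds.
\end{thm}

\begin{proof}
The weights of $S^m$ are the $\mu\in\Z_{\ge0}^r$ with $\sum\mu_a=m$. Summing over
them, we have, for $a\ne b$,
\[
\sum_\mu\mu_a=\binom{m+r-1}{r},\qquad
\sum_\mu\binom{\mu_a}2=\sum_\mu\mu_a\mu_b=\binom{m+r-1}{r+1}.
\]
Hence $c_1(S^m\cF)=\binom{m+r-1}{r}c_1$, and we may take $u_W=\binom{m+r}{r+1}$
and $v_W=\binom{m+r-1}{r+1}$. By Proposition \ref{p:tensor}, the formula holds
with $\eta_m=\eta(S^m\cF)$. The rank of $S^m\cF$ is $\binom{m+r-1}{r-1}$.
The defect depends only on the associated reflexive module, so we may bound it
by applying Theorem \ref{t:defect} on one fixed good resolution.
\end{proof}

The theorem has the following ring-theoretic form.

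\begin{cor}
Let $M$ be a finitely generated torsion-free $A$-module of rank $r\ge1$, and let
$M^m$ be $S^mM$ modulo torsion. Then
\[
\lim_{m\to\infty}\frac{(r+1)!}{m^{r+1}}\,\ell_A\bigl((M^m)^{**}/M^m\bigr)
\]
is a rational number. It equals $c_2(\cF)-c_1(\cF)^2$, where $X$ is chosen so
that $\cF=\pi^*M/\mathrm{torsion}$ is locally free.
\end{cor}

\begin{proof}
We have $(M^m)^{**}=H^0(X\setminus E,S^m\cF)$. As $S^m\cF$ is generated by global
sections, Lemma \ref{l:affine} gives $h^1(S^m\cF)=O(m^{r-1})$. Moreover,
$\bigoplus_mH^0(S^m\cF)$ is a finite module over the Rees algebra
$\bigoplus_mM^m$, which is a domain of dimension $r+2$. The quotient is killed by
a power of $\m$, so it has dimension at most $r+1$. Hence
$\ell_A(H^0(S^m\cF)/M^m)=O(m^r)$. Now apply Theorems \ref{t:wahl} and \ref{t:rat}.
\end{proof}

\section{Reflexive sheaves on normal projective surfaces}\label{s:proj}

Let $S$ be a normal projective surface over $k$, with a good resolution
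$\pi\colon X\to S$ that is an isomorphism over $S_{\mathrm{reg}}$. Let $\cE$ be a
reflexive sheaf of rank $r$ on $S$, and put $\cF=(\pi^*\cE)^{**}$. In this section
$c_j$ denotes the global Chern classes, and $c_j(x,\cF)$, $\ve(x,\cF)$ denote the
local invariants at a singular point $x$. Following \cite{L1}, set
\[
c_2(\cE)=c_2(\cF)-\sum_xc_2(x,\cF).
\]
This number is rational by Theorem \ref{t:rat}. Weil divisors on $S$ are pulled
back and intersected in the sense of Mumford. We write $\ch_2=c_1^2/2-c_2$.

\begin{thm}\label{t:global}
There are a finite Galois morphism $f\colon Y\to X$ from a smooth projective
surface and an equivariant bundle $\cH$ on $Y$, equal to $f^*\cF$ over
$S_{\mathrm{reg}}$, such that
\[
c_1(\cH)\equiv f^*\pi^*c_1(\cE),\qquad c_2(\cH)=(\deg f)\,c_2(\cE).
\]
\end{thm}

\begin{proof}
Over the henselization at each singular point, take a pair $(\cG,\al)$ giving a
numerically flat model. These data are determined on a thickening of the
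exceptional set, so they come from one flagged modification $\cG$ of $\cF$ on $X$.
By \cite[Theorem 1-1-1]{KMM}, there is a finite Galois morphism $f\colon Y\to X$
with $Y$ smooth and all $\al_{i,a}f^*E_i$ integral. Put $\cH=\cG_\al$.

Over each henselization, $Y$ splits into covers whose degrees add up to $\deg f$.
On each of them the local invariants $c_1$ and $\ve$ of $\cH$ vanish. The
vanishing of $c_1$ gives the first equality. The Riemann--Roch theorem on $Y$,
together with \eqref{eq:index} and Lemma \ref{l:mod} (2), gives
\[
\ch_2(\cH)-\ch_2(f^*\cF)=(\deg f)\sum_x\ve(x,\cF).
\]
Thus $\ch_2(\cH)=(\deg f)\ch_2(\cE)$, and the second equality follows.
\end{proof}

We deduce Bogomolov's inequality and a criterion for flatness, with no
restriction on the singularities. For Bogomolov type inequalities in positive
characteristic, see \cite{L2}.

\begin{cor}
Let $H$ be an ample divisor on $S$.
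\begin{enumerate}
\item If $\cE$ is slope $H$-semistable, then $2r\,c_2(\cE)\ge(r-1)c_1(\cE)^2$.
\item Let $k=\C$. If $\cE$ is slope $H$-stable and $c_1(\cE)H=\ch_2(\cE)=0$, then
$\cE|_{S_{\mathrm{reg}}}$ is the flat bundle of a unitary representation of
$\pi_1(S_{\mathrm{reg}})$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Take $f$ and $\cH$ from Theorem \ref{t:global}. The divisor $L=f^*\pi^*H$ is
nef and big. An invariant saturated subsheaf $\cH'\subset\cH$ is, over
$S_{\mathrm{reg}}$, the pull-back of a saturated subsheaf $\cE'\subset\cE$, and
$c_1(\cH')L=(\deg f)c_1(\cE')H$. The maximal destabilizing subsheaf of $\cH$ is
invariant, so $\cH$ is $L$-semistable.

By Bogomolov's theorem \cite[Theorem 7.3.3]{HL}, a torsion-free sheaf on $Y$
violating the inequality has a subsheaf such that the difference of the two
classes $c_1/\mathrm{rank}$ lies in the open positive cone. This difference has
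positive degree on $L$. Hence the inequality holds for all $L$-semistable
sheaves, in particular for $\cH$, and therefore for $\cE$.

(2) Filter $\cH$ with torsion-free $L$-stable quotients $\cH_j$ of degree zero,
where $\cH_1\subset\cH$. By the inequality just used and the Hodge index theorem,
\[
\ch_2(\cH_j)\le\ch_2(\cH_j^{**})\le
\frac{c_1(\cH_j)^2}{2\operatorname{rank}\cH_j}\le0 .
\]
The left sides add up to zero. So each $\cH_j$ is locally free with
$c_1\equiv0$ and $c_2=0$.

Let $H'$ be an invariant ample divisor on $Y$. The $L$-degrees of the subsheaves
of $\cH_j$ are integers, and their $H'$-degrees are bounded above. Hence all
$\cH_j$ are stable for the ample divisor $mL+H'$ when $m\gg0$, and $\cH$ is
semistable for it. The sum of the Galois translates of $\cH_1$ is then a direct
sum of some of them, and is saturated. It is invariant of degree zero, so it
equals $\cH$ by the stability of $\cE$.

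By Donaldson's theorem \cite{Do}, a polystable bundle with $c_1\equiv0$ and
$c_2=0$ has a unique flat unitary connection compatible with its holomorphic
structure. This connection on $\cH$ is Galois invariant, and averaging gives an
invariant flat metric. At a point over $S_{\mathrm{reg}}$, the stabilizer acts
trivially on the fibre of $\cH=f^*\cF$, so it fixes the germs of flat sections.
These germs and the metric therefore descend to $S_{\mathrm{reg}}$.
\end{proof}

\section{Examples on cone singularities}\label{s:ex}

Let $C$ be a smooth projective curve and $D$ a divisor of degree $d>0$ on $C$.
Let $A$ be the henselization of $\bigoplus_{j\ge0}H^0(\cO_C(jD))$ at the vertex.
The total space of $\cO_C(-D)$ gives a resolution $X$ with a projection
$p\colon X\to C$, and $E\cong C$ has $E^2=-d$.

\begin{ex}[cf. \cite{Wa} for $r=2$]
Let $V$ be a bundle on $C$ with Harder--Narasimhan filtration
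$V_1\subset V_2\subset\cdots$, whose quotients have ranks $r_j$ and slopes
$\mu_j$. Put $\cF=p^*V$. On a suitable Kawamata cover, the bundle
\[
\cH=\sum_j(f^*p^*V_j)\Bigl(\frac{\mu_j}{d}f^*E\Bigr)
\]
is an iterated extension of numerically flat bundles. So it is the numerically
flat model of $\cF$. Lemma \ref{l:mod} (1), applied to flags refining the
filtration, gives
\[
\ve(\cF)=\frac1{2d}\sum_jr_j\mu_j^2,\qquad
c_2(\cF)=\frac1{2d}\Bigl(\sum_jr_j\mu_j^2-(\deg V)^2\Bigr).
\]
If $C$ has positive genus, we may take $V$ stable of rank $r$ and degree one.
Then $c_2(\cF)=(1-r)/(2dr)$. Thus the denominator in Theorem \ref{t:rat} must
depend on both the rank and the graph.
\end{ex}

\begin{ex}
Let $C=\mathbb P^1$, $d=2$ and $\cL=p^*\cO_C(1)$. Then $K_X=0$, $\chi(\cL)=0$ and
$\ve(\cL)=1/4$, so $\eta(\cL)=-1/4$. Also $\eta(\cO_X)=0$, and
$\cL^{\otimes2}\cong\cO_X(-E)$. For $\cF=\cL^{\oplus r}$, Lemma \ref{l:mod} (2) and
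Proposition \ref{p:tensor} give
\[
\eta_m=\begin{cases}
0&\text{if $m$ is even},\\[2pt]
-\frac14\binom{m+r-1}{r-1}&\text{if $m$ is odd}.
\end{cases}
\]
So no polynomial approximates $\chi(S^m\cF)$ to within $o(m^{r-1})$, and the
error term in Theorem \ref{t:wahl} has the optimal order.
\end{ex}

\begin{quest}
Is $\chi(S^m\cF)$ always a quasi-polynomial in $m$ for $m\gg0$?
\end{quest}

\end{document}
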